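\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\opt}{opt}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\cube}{\{-1,1\}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\rk}{\mathrm{rk}_{\mathsf{psd}}}
\newcommand{\inst}{\mathfrak I}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\corr}{\textup{\textsc{corr}}}
\newcommand{\cut}{\textup{\textsc{cut}}}
\newcommand{\stab}{\textup{\textsc{stab}}}

\title{\bf Nearly optimal lower bounds on the size of\\ semidefinite programming relaxations}
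\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the positive semidefinite rank of the pattern matrices studied by Lee, Raghavendra, and Steurer. If a nonnegative function on the discrete cube has sum-of-squares degree $2k$, then its pattern matrix on $n$ variables has psd rank between $\Omega((n/\log n)^k)$ and $O(n^k)$. The exponent in the previous lower bound was $(k-1)/2$. Our bound is uniform in $k$, and for constraint satisfaction problems it does not depend on the norm of a pseudo-density.

It follows that semidefinite programming (SDP) relaxations of size $O(n^t)$ for a constraint satisfaction problem are exactly as strong as $\lfloor t\rfloor$ levels of the sum-of-squares hierarchy. At the other end of the scale, a relaxation that beats $7/8$ for \textsc{max 3-sat} must have size $2^{\Omega(n)}$. This is optimal, and improves the recent bound $\exp(\Omega(n/\log^2 n))$ of Kothari and Lin. The cut and correlation polytopes have semidefinite extension complexity $2^{\Theta(n)}$.
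\end{abstract}

\tableofcontents

\section{Introduction}

Semidefinite programs give the best known approximation guarantees for many combinatorial problems, and the sum-of-squares hierarchy \cite{Las01,Par00} is the standard way of producing them. On $n$ boolean variables, its $d$-th level is an SDP of size about $n^d$. Can a different SDP of the same size do better? Since the work of Yannakakis \cite{Yan91}, it has been understood that questions of this kind are about factorizations of explicit matrices, and that they might be answered without complexity assumptions.

For linear programs, exponential lower bounds are known for the cut polytope \cite{FMPTW12} and the matching polytope \cite{Rot14}. For constraint satisfaction problems (CSPs), general LPs can be simulated by the Sherali--Adams hierarchy with a polynomial loss \cite{CLRS13,KMR17}. Lee, Raghavendra, and Steurer \cite{LRS15} proved the first super-polynomial bounds for general SDPs, by converting lower bounds on sum-of-squares degree into lower bounds on positive semidefinite rank. Their conversion loses a factor of two in the exponent, and it deteriorates quickly as the degree grows.

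Two recent papers made major progress on the second defect. A manuscript of OpenAI \cite{Ope26} shows that SDP formulations of the perfect matching polytope have size $2^{\Omega(n)}$. Kothari and Lin \cite{KL26} prove a new conversion theorem, and deduce that beating a random assignment for \textsc{max 3-sat} requires size $\exp(\Omega(n/\log^2 n))$. Both arguments give up a constant factor in the exponent, and both are designed for degree linear in the number of variables.

In this paper we prove a conversion theorem that has the correct exponent and applies at every degree. Its main ingredient is a trace inequality for Schatten $p$-norms with $p$ close to $1$. The inequality lets us factor an average of positive semidefinite matrices one block of variables at a time, with no loss from block to block.

\paragraph{Organization.}
The rest of the introduction states the applications and then the main theorem. Section~\ref{sec:overview} outlines the proof and compares it with earlier ones. Section~\ref{sec:main} derives the main theorem from a smoothing theorem, which is proved in Section~\ref{sec:smoothing}. Sections~\ref{sec:polytopes} and~\ref{sec:csp} treat polytopes and CSPs, respectively.

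\subsection{Spectrahedral lifts of polytopes}

Let $\cS^r_+$ be the cone of $r\times r$ real positive semidefinite (psd) matrices. A \emph{spectrahedron of size $r$} is the intersection of $\cS_+^r$ with an affine subspace. For a polytope $P$, let $\rk(P)$ be the least size of a spectrahedron that has $P$ as a linear image.

We consider three families. The correlation polytope $\corr_n$ is the convex hull of the matrices $xx^T$ with $x\in\{0,1\}^n$. The cut polytope $\cut_n$ is the convex hull of the cuts of $K_n$. The polytope $\stab(G)$ is the convex hull of the independent sets of a graph $G$.

\begin{theorem}\label{thm:polytopes}
Each of the quantities
\[
\rk(\corr_n),\qquad \rk(\cut_n),\qquad \max_{n\text{-vertex }G}\rk(\stab(G))
\]
is $2^{\Theta(n)}$.
\end{theorem}

The lower bounds in \cite{LRS15} are $2^{\Omega(n^{2/13})}$ for the first two and $2^{\Omega(n^{1/13})}$ for the third. Their estimate for the underlying knapsack matrices was sharpened in \cite{GHR26}. The method of \cite{KL26} comes within a polylogarithmic factor of the right exponent. We do not discuss the TSP polytope, for which an exponential bound follows from \cite{Ope26} and the reduction in \cite{Yan91}.

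\subsection{Semidefinite relaxations of constraint satisfaction problems}

Fix a boolean CSP $\Pi$ whose predicates have arity at most $\kappa$. We identify an instance with the function $\inst:\cube^n\to[0,1]$ giving the fraction of satisfied constraints, and write $\opt(\inst)$ for its maximum.

We use the model of \cite{LRS15}. An \emph{SDP relaxation of size $r$} consists of a spectrahedron of size $r$, a point $Y_x$ in it for each assignment $x$, and an affine function $\ell_\inst$ for each instance, such that $\ell_\inst(Y_x)=\inst(x)$. The \emph{value} of $\inst$ is the supremum of $\ell_\inst$ on the spectrahedron. For $0\le s\le c\le1$, the relaxation \emph{achieves a $(c,s)$-approximation} if every instance with $\opt(\inst)\le s$ has value at most $c$.

Let $\Sigma_d$ be the cone of sums of squares of functions of degree at most $d$ on the cube. For $2d\ge\kappa$, \emph{level $d$} of the sum-of-squares hierarchy (degree $2d$) is an SDP relaxation of size $\sum_{j\le d}\binom nj$, with value $\min\{c: c-\inst\in\Sigma_d\}$; see \cite[\S6.1]{LRS15}.

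Our first result says that the power of SDPs of size $n^t$ changes only when $t$ passes an integer.

\begin{theorem}\label{thm:staircase}
Let $t\ge\lceil\kappa/2\rceil$ be real and let $0\le s\le c\le 1$. Then $\Pi$ has SDP relaxations of size $O(n^t)$ achieving a $(c,s)$-approximation for all $n$ if and only if level $\lfloor t\rfloor$ of the sum-of-squares hierarchy achieves a $(c,s)$-approximation for all $n$.
\end{theorem}

The simulation in \cite{LRS15} needs about $2t$ levels. The difference is already visible at the first level. The Goemans--Williamson relaxation \cite{GW95} has linear size and ratio $\alpha_{\mathrm{GW}}\approx0.878$, and any improvement on it needs nearly quadratic size.

\begin{corollary}\label{cor:maxcut}
Fix $\alpha>\alpha_{\mathrm{GW}}$. An SDP relaxation of \textup{\textsc{max cut}} whose value is at most $\opt(\inst)/\alpha$ on all $n$-vertex instances has size $\Omega(n^2/\log^2 n)$.
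\end{corollary}

The simulation extends to all levels, at the cost of a logarithmic factor in the number of variables.

\begin{theorem}\label{thm:allscales}
There are universal constants $c_0,C_0>0$ with the following property. Suppose that $2(k-1)\ge\kappa$ and that level $k-1$ does not achieve a $(c+\e,s)$-approximation for $\Pi$ on $m$ variables, where $\e>0$ and $0\le s\le c\le 1$. If an SDP relaxation of size $r$ achieves a $(c,s)$-approximation on $n\ge2m$ variables, then
\[
r+1\ \ge\ \frac{\e^2}{2^{\kappa+2}}\left(\frac{c_0\,n}{m\log(en/k)}\right)^{k}.
\]
In particular, $r+1\ge\e^22^{k-\kappa-2}$ whenever $n\ge C_0\,m\log(em/k)$.
\end{theorem}

For a predicate $P$, let \textsc{max-$P$} be the problem whose constraints apply $P$ to literals, and let $\rho_P$ be the fraction of inputs that satisfy $P$.

\begin{theorem}\label{thm:pairwise}
Suppose that the satisfying assignments of $P$ support a pairwise uniform distribution, and fix $\rho_P<c<1$. There are $\alpha,\tau_0>0$ such that the following holds for large $n$ and all $\tau\in[n^{-1/5},\tau_0]$. Every SDP relaxation achieving a $(c,\rho_P+\tau)$-approximation for \textup{\textsc{max-$P$}} on $n$ variables has size at least
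\[
\exp\!\big(\alpha\,\tau^4n/\log^2(1/\tau)\big).
\]
In particular, for fixed $s\in(\rho_P,c]$, a $(c,s)$-approximation requires size $2^{\Omega(n)}$.
\end{theorem}

This covers \textsc{max 3-sat} and \textsc{max 3-xor}. For fixed $s$, the previous bound was $\exp(\Omega(n/\log^2n))$ \cite[Thm.~2.1]{KL26}. The new bound is optimal up to the constant in the exponent, because level $n$ is exact.

\subsection{Positive semidefinite rank and sum-of-squares degree}

The \emph{psd rank} $\rk(M)$ of a nonnegative matrix $M$ is the least $r$ for which one can write $M_{ij}=\Tr(A_iB_j)$ with $A_i,B_j\in\cS^r_+$. For $f:\cube^m\to\R_+$ and $n\ge m$, the pattern matrix of \cite{LRS15} is
\[
M_n^f(S,x)=f(x_S),\qquad S\subseteq[n],\ |S|=m,\quad x\in\cube^n,
\]
where $x_S$ lists the coordinates in $S$ in increasing order. The \emph{sum-of-squares degree} of $f$ is $2k$, where $k$ is the least integer with $f\in\Sigma_k$.

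\paragraph{Main theorem.}
All of the results above come from the following estimate.

\begin{theorem}\label{thm:main}
Let $1\le k\le m$, $\e>0$, and $f:\cube^m\to[0,1]$. Assume one of the following.
\begin{enumerate}
\item[\textup{(a)}] $\E|f-g|\ge\e$ for every $g\in\Sigma_{k-1}$.
\item[\textup{(b)}] $\deg(f)\le2(k-1)$, $\ \sum_T|\hat f(T)|\le1$, and $f+\e\notin\Sigma_{k-1}$.
\end{enumerate}
Then for every $n\ge2m$,
\[
\rk(M_n^f)\ \ge\ \e^2\left(\frac{c_0\,n}{m\log(en/k)}\right)^k,
\]
where $c_0>0$ is a universal constant.
\end{theorem}

\begin{corollary}\label{cor:exponent}
If $f:\cube^m\to\R_+$ has sum-of-squares degree $2k\ge2$, then there is a $C_f>0$ such that for all $n\ge2m$,
\[
C_f\left(\frac n{\log n}\right)^{k}\ \le\ \rk(M_n^f)\ \le\ \sum_{j\le k}\binom nj .
\]
\end{corollary}

\paragraph{Comparison with earlier bounds.}
The main theorem of \cite{LRS15} gives the same upper bound, and the lower bound $C_f(n/\log n)^{(k-1)/2}$. Its quantitative form starts from a pseudo-density $D$ of degree $d=2k-2$ with $\E Df<-\e$, and reads
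\[
\rk(M_n^f)\gtrsim\left(\frac{c\,\e\,n}{d\,m^2\|D\|_\infty\log n}\right)^{d/4}\left(\frac{\e}{\|D\|_\infty}\right)^{3/2}\sqrt{\E f}.
\]
Kothari and Lin \cite[Thm.~1.10]{KL26} assume instead that $\E D\,T_\rho f<-\e$, where $T_\rho$ is the noise operator. They prove, for $2\le p\le\lceil d/4\rceil$, that
\[
\rk(M_n^f)\ge\left(\frac{n\,d\log(1/\rho)}{C\,m\,p\log^2p}\right)^{p/2}\frac{\e}{2\|D\|_\infty\sqrt{\E f}} .
\]
The exponent of $n$ here is about $k/4$.

A pseudo-density as in \cite{LRS15} gives hypothesis (a) with $\e/\|D\|_\infty$ in place of $\e$. Under hypothesis (b), the norm $\|D\|_\infty$ does not enter at all. This matters for sublinear $k$. The general bound on $\|D\|_\infty$ is then $(m/k)^{O(k)}$, and absorbing it in the estimate of \cite{KL26} requires $n/m$ to be a power of $m/k$. In Theorem~\ref{thm:main}, a ratio $n/m$ of order $\log(em/k)$ suffices.

We do not know whether the factor $\log(en/k)$ can be removed. In particular, a gap of $(\log n)^k$ remains in Corollary~\ref{cor:exponent}.

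\section{Proof overview and setup}\label{sec:overview}

\subsection{Preliminaries}

Logarithms are natural, and expectations over finite sets are uniform unless we say otherwise. For $z,w\in\cube^m$, we write $wz$ for the coordinatewise product. For $T\subseteq[m]$, put $\chi_T(z)=\prod_{i\in T}z_i$. Fourier coefficients $\hat f(T)=\E f\chi_T$ and degrees of matrix-valued functions are taken entrywise. We will use Bonami's inequality \cite[Ch.~9]{OD14}: for $q:\cube^m\to\R$,
\begin{equation}\label{eq:bonami}
(\E q^4)^{1/2}\le\sum_T3^{|T|}\,\hat q(T)^2 .
\end{equation}

\medskip\noindent{\bf Matrices.}
We write $\langle X,Y\rangle=\Tr(X^TY)$ and $\|X\|_F^2=\langle X,X\rangle$. For $X\succeq0$ and $p\ge1$, the Schatten norm $\|X\|_p=(\Tr X^p)^{1/p}$ is at most $\Tr X$.

Two facts from \cite[Ch.~V]{Bha97} are needed. First, if $0\preceq X\preceq X'$ and $0<\delta\le1$, then $X^\delta\preceq (X')^\delta$. Second, let $\phi$ be smooth on $(0,\infty)$, let $X\succ0$ have eigenvalues $\lambda_i$, and let $Y$ be symmetric. Then, in an eigenbasis of $X$,
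\begin{equation}\label{eq:DK}
\Big(\tfrac{d}{dt}\big|_{t=0}\,\phi(X+tY)\Big)_{ij}=\frac{\phi(\lambda_i)-\phi(\lambda_j)}{\lambda_i-\lambda_j}\,Y_{ij},
\end{equation}
where the quotient means $\phi'(\lambda_i)$ if $\lambda_i=\lambda_j$. In particular, $\frac d{dt}\big|_{t=0}\Tr\phi(X+tY)=\Tr(\phi'(X)Y)$.

\medskip\noindent{\bf Pseudo-expectations.}
A \emph{level-$d$ pseudo-expectation} is a linear functional $\pE$ on all functions $\cube^m\to\R$ such that
\[
\pE[1]=1,\qquad \pE[q^2]\ge0\ \text{ if }\deg(q)\le d,\qquad \pE[\chi_T]=0\ \text{ if }|T|>2d .
\]
The last condition is a convention for extending $\pE$ beyond degree $2d$. On functions of degree at most $d$, the form $(q,q')\mapsto\pE[qq']$ is psd. Hence it satisfies the Cauchy--Schwarz inequality, and $q\mapsto\pE[q^2]^{1/2}$ is a seminorm. Splitting a character into two halves shows that $|\pE\chi_T|\le1$ for all $T$, and so
\begin{equation}\label{eq:l1}
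|\pE f|\le\sum_T|\hat f(T)|\qquad\text{for every }f .
\end{equation}

The cone $\Sigma_d$ is closed: it is a linear image of a psd cone, under a map that sends the trace of a Gram matrix to the mean of the function. By separation, if $\deg(f)\le2d$ and $f\notin\Sigma_d$, then $\pE f<0$ for some level-$d$ pseudo-expectation. (A separating functional can be normalized, because if it vanished on $1$, then by Cauchy--Schwarz it would vanish on all functions of degree at most $2d$.)

\medskip\noindent{\bf From spectrahedra to factorizations.}
We recall one direction of the factorization theorem of \cite{FMPTW12,GPT13}.

\begin{lemma}\label{lem:lift}
Let $Y_j$ be finitely many points of a spectrahedron of size $r$, and let $\ell_i$ be finitely many affine functions that are nonnegative on it. Then the matrix $(\ell_i(Y_j))$ has psd rank at most $r+1$.
\end{lemma}

\begin{proof}
After passing to the smallest face of $\cS_+^r$ that contains the spectrahedron, we may assume that it has a positive definite point. By strong duality, there are $\Lambda_i\succeq0$ and $\lambda_i\ge0$ with $\ell_i(Y)=\Tr(\Lambda_iY)+\lambda_i$ on the spectrahedron. Use the factors $\Lambda_i\oplus\lambda_i$ and $Y_j\oplus1$.
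\end{proof}

\subsection{Factorizations, smoothing, and truncation}

The plan is the one introduced in \cite{LRS15}. From a small psd factorization, we produce a representation of $f$ as a sum of squares. We show that the squared functions have little weight in degrees $k$ and above, and then discard that weight. To reach the exponent $k$, each step has to be done with almost no loss.

\medskip\noindent{\bf Rescaling in the trace.}
Bri\"et, Dadush, and Pokutta \cite{BDP15} showed that psd factors can be rescaled to have small operator norms. Passing from an operator norm to a trace costs a factor $r$, and this is the source of the factor two in the exponents of \cite{LRS15}. We control the traces directly, by the maximum-determinant argument familiar from John's theorem and from \cite{KW60}.

\begin{lemma}\label{lem:rescale}
A nonzero matrix $M$ with entries in $[0,1]$ and psd rank $r$ has a factorization $M_{ij}=\Tr(A_iB_j)$ with $A_i,B_j\in\cS_+^r$, $\Tr A_i\le1$, and $\Tr B_j\le r$.
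\end{lemma}

\begin{proof}
Take any factorization of size $r$. By minimality of $r$, the $B_j$ have no common kernel. So a matrix $\bar B$ of maximum determinant in their convex hull is positive definite. The derivative of $\log\det((1-t)\bar B+tB_j)$ at $t=0$ is $\Tr(\bar B^{-1}B_j)-r$, and it cannot be positive. Also $\Tr(A_i\bar B)\le1$, since this is a convex combination of entries of $M$. Replace $A_i$ by $\bar B^{1/2}A_i\bar B^{1/2}$ and $B_j$ by $\bar B^{-1/2}B_j\bar B^{-1/2}$.
\end{proof}

\medskip\noindent{\bf Smoothing.}
We divide the variables into $m$ blocks of length $b\approx n/2m$, and let each row of the matrix read one variable from each block. Averaging the column factor over the unread variables gives a psd-valued function of $m$ bits. We will write it as $FF^T$, where the Fourier weight of $F$ decays by a factor close to $b$ in each degree.

Both \cite{Ope26} and \cite{KL26} factor an averaged matrix in order to obtain Fourier decay. The closest antecedent of our argument is the smoothing theorem in \cite[\S4]{Ope26}. It builds the factor one block at a time, tracks the Frobenius norm of a weighted Gram matrix of its coefficients, and finally bounds a trace using the rank. We follow the same scheme. In our setting, that theorem would give decay of order $\sqrt b$ per degree, with a prefactor $2^{O(m)}\sqrt r$. This appears sufficient for the $2^{\Omega(n)}$ conclusions in Theorems~\ref{thm:polytopes} and~\ref{thm:pairwise}, although we have not seen them stated. It does not give the right exponent, and the prefactor is too large when $k\ll m$.

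We track the Schatten $(1+\delta)$-norm instead, with $\delta\approx1/\log(en/k)$, and use a different step within each block. To see why this can work, consider the scalar function $1+\beta x$ of one bit. Its square root has weight about $\beta^2$ in degree one, and multiplying this weight by $K$ raises the potential by about $K\beta^2$. Averaging out $x$ lowers the potential by about $\delta\beta^2$. Only one of the $b$ bits in a block is kept, so we can afford $K\approx\delta b$. Section~\ref{sec:smoothing} carries this out for matrices, and shows that the potential never increases.

\medskip\noindent{\bf Truncation.}
Discarding the high-degree part of $F$ causes a small error in $L^1$, which settles case (a). For case (b), the error must be small against every pseudo-expectation, and $\|D\|_\infty$ may be very large. As in Sherstov's pattern matrices \cite{She11}, we let each row also negate an arbitrary set of the variables that it reads. The error then becomes a convolution. Parseval's identity bounds the square of the high part in Fourier $\ell_1$ norm. The cross term between the low and high parts requires a substitute for the Cauchy--Schwarz inequality beyond the degree of the pseudo-expectation (Lemma~\ref{lem:cs}).

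\section{PSD rank and sum-of-squares degree}\label{sec:main}

Let $x=(x_1,\dots,x_m)$ consist of $m$ blocks $x_i\in\cube^b$. For $\sigma\in[b]^m$, put $x_\sigma=(x_{1,\sigma_1},\dots,x_{m,\sigma_m})$. Define a matrix with rows $(\sigma,w)\in[b]^m\times\cube^m$ and columns $x$ by
\[
N_b^f\big((\sigma,w),x\big)=f(w\,x_\sigma).
\]
We prove the main theorem in the following form.

\begin{theorem}[Block form of Theorem~\ref{thm:main}]\label{thm:block}
Let $f,k,\e$ satisfy hypothesis \textup{(a)} or \textup{(b)} of Theorem~\ref{thm:main}. For every $b\ge1$, with $L=\log(2ebm/k)$,
\[
\rk(N_b^f)\ge\e^2\left(\frac{b}{10^{10}L}\right)^k .
\]
\end{theorem}

\subsection{A representation with decaying coefficients}

The next theorem is proved in Section~\ref{sec:smoothing}.

\begin{theorem}[Smoothing]\label{thm:smoothing}
Let $0<\delta\le1$, $b\ge16/\delta$, and $K=(\delta b/16)^{1/(1+\delta)}$. Let $B:(\cube^b)^m\to\cS_+^r$ satisfy $\Tr B(x)\le\beta$ for all $x$. Then for each $\sigma\in[b]^m$ there is a matrix-valued function $F_\sigma(u)=\sum_{T\subseteq[m]}\chi_T(u)F_{\sigma,T}$ such that
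\[
\E_x\big[B(x)\,\big|\,x_\sigma=u\big]=F_\sigma(u)F_\sigma(u)^T\qquad\text{for all }u\in\cube^m,
\]
and for every $0\le j\le m$,
\begin{equation}\label{eq:weights}
W_j:=\E_\sigma\sum_{|T|=j}\|F_{\sigma,T}\|_F^2\ \le\ \beta\left(r\binom mj\right)^{\delta}K^{-j}.
\end{equation}
\end{theorem}

\begin{proposition}\label{prop:rep}
Let $f:\cube^m\to[0,1]$ be nonzero, $1\le k\le m$, and $r=\rk(N_b^f)$. Suppose that $b\ge16L$ and $r\le e^{kL}$. Then there are psd matrices $A_{\sigma,w}$ of trace at most $1$, and matrix-valued functions $F_\sigma$, such that
\begin{equation}\label{eq:rep}
f(z)=\E_{\sigma,w}\big\langle A_{\sigma,w}F_\sigma(wz),F_\sigma(wz)\big\rangle\qquad\text{for all }z,
\end{equation}
and the weights defined in \eqref{eq:weights} satisfy $W_j\le r\,(16e^3L/b)^j$ for all $j\ge k$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rescale}, we can write $f(wx_\sigma)=\Tr(A_{\sigma,w}B(x))$ with $\Tr A_{\sigma,w}\le1$ and $\Tr B(x)\le r$. Apply Theorem~\ref{thm:smoothing} with $\beta=r$ and $\delta=1/L$, noting that $L>1$. Averaging the factorization over all $x$ with $x_\sigma=wz$, and then over $\sigma$ and $w$, gives \eqref{eq:rep}.

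Since $b\le e^L$, we have
\[
K\ge(\delta b/16)^{1-\delta}\ge(\delta b/16)\,b^{-\delta}\ge b/(16eL).
\]
For $j\ge k$, we have $r^\delta\le e^k\le e^j$ and $\binom mj^\delta\le(em/k)^{j\delta}\le e^j$. Substitute these three bounds into \eqref{eq:weights}.
\end{proof}

\subsection{Analysis of the truncation error}

Fix a representation as in Proposition~\ref{prop:rep}, and put $d=k-1$. Write $F_\sigma=G_\sigma+H_\sigma$, where $G_\sigma$ contains the terms with $|T|\le d$ and $H_\sigma$ contains those with $|T|\ge k$. Abbreviate $A=A_{\sigma,w}$, $G=G_\sigma(wz)$, and $H=H_\sigma(wz)$. Then $f=g+2\varphi+h$, where
\[
g(z)=\E_{\sigma,w}\langle AG,G\rangle,\qquad
\varphi(z)=\E_{\sigma,w}\langle AG,H\rangle,\qquad
h(z)=\E_{\sigma,w}\langle AH,H\rangle .
\]
Since $\langle AG,G\rangle=\|A^{1/2}G\|_F^2$, we have $g\in\Sigma_d$. We bound the other two terms using
\[
\eta:=\sum_{j\ge k}10^{5j}\,W_j .
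\]

\begin{lemma}\label{lem:L1}
$\E|f-g|\le3\sqrt\eta$.
\end{lemma}

\begin{proof}
The functions $G_\sigma$ and $H_\sigma$ have disjoint Fourier supports, so $\E\varphi=0$. Hence $\E g+\E h=\E f\le1$, and both terms are nonnegative. Since $A\preceq\Id$, Parseval's identity gives $\E h\le\sum_{j\ge k}W_j\le\eta$. By Cauchy--Schwarz, $\E|\varphi|\le(\E g\cdot\E h)^{1/2}$. Therefore $\E|f-g|\le2\sqrt{\E h}+\E h\le3\sqrt{\eta}$.
\end{proof}

The corresponding statement for pseudo-expectations is the following.

\begin{proposition}\label{prop:pseudo}
Suppose that $d\ge1$, $\sum_T|\hat f(T)|\le1$, and $\eta\le1$. Then $\pE f\ge-7\sqrt\eta$ for every level-$d$ pseudo-expectation $\pE$.
\end{proposition}

The proof uses two lemmas, one for $h$ and one for $\varphi$.

\begin{lemma}\label{lem:h}
$\sum_T|\hat h(T)|\le\eta$.
\end{lemma}

\begin{proof}
Put $C_\sigma=H_\sigma H_\sigma^T$, and let $A_\sigma$ denote the function $w\mapsto A_{\sigma,w}$. Then $h(z)=\E_{\sigma,w}\langle A_\sigma(w),C_\sigma(wz)\rangle$, so $\hat h(T)=\E_\sigma\langle\hat A_\sigma(T),\hat C_\sigma(T)\rangle$. We have $\|A_{\sigma,w}\|_F\le1$ and $\|C_\sigma(u)\|_F\le\|H_\sigma(u)\|_F^2$. Cauchy--Schwarz and Parseval's identity therefore give
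\[
\sum_T|\hat h(T)|\le\E_\sigma\Big(\E_u\|H_\sigma(u)\|_F^4\Big)^{1/2}.
\]
The function $\|H_\sigma\|_F^2$ is the sum of the squares of the entries of $H_\sigma$. Apply the triangle inequality in $L^2$, and then \eqref{eq:bonami} to each entry. This bounds the right-hand side by $\sum_{j\ge k}3^jW_j\le\eta$.
\end{proof}

Cauchy--Schwarz does not apply to $\pE[\chi_Tq]$ when $|T|>d$. The next lemma recovers it at an exponential price. It is important that $\pE'$ does not depend on $T$.

\begin{lemma}\label{lem:cs}
Let $d\ge1$. For every level-$d$ pseudo-expectation $\pE$ there is a level-$d$ pseudo-expectation $\pE'$ such that
\[
\big|\pE[\chi_T\,q]\big|^2\le10^{5|T|}\,\pE'[q^2]
\qquad\text{whenever }|T|\ge d\text{ and }\deg(q)\le d .
\]
\end{lemma}

\begin{proof}
Put $\rho_l=l/2d$ for $l=0,\dots,d$. Choose $l$ uniformly, and then choose $\xi\in\cube^m$ with independent coordinates of mean $\rho_l$. Write $q^\xi(z)=q(\xi z)$, and define $\pE'[q]=\E_{l,\xi}\pE[q^\xi]$. This is a level-$d$ pseudo-expectation.

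Fix $T$ and $q$. For $U\subseteq T$ and $0\le i\le d$, let $q_{U,i}$ be the sum of the terms $\hat q(S)\chi_S$ with $S\cap T=U$ and $|S\setminus T|=i$. These functions sum to $q$. We first claim that
\begin{equation}\label{eq:cs1}
\big|\pE[\chi_Tq_{U,i}]\big|\le\pE[q_{U,i}^2]^{1/2}.
\end{equation}
Every character in $\chi_Tq_{U,i}$ has degree $|T\setminus U|+i$. If this exceeds $2d$, the left-hand side is zero. Otherwise, partition $T\setminus U$ into sets $T_1,T_2$ with $|T_1|\le d$ and $|T_2|\le d-i$. Then $\chi_Tq_{U,i}$ is the product of $\chi_{T_1}$ and $\chi_{T_2}\chi_Uq_{U,i}$. Both have degree at most $d$, and their squares are $1$ and $q_{U,i}^2$. So \eqref{eq:cs1} follows from Cauchy--Schwarz.

Next we express $q_{U,i}$ through the functions $q^\xi$. Let $a_{l,i}$ be the coefficient of $t^i$ in the Lagrange polynomial $\prod_{l'\ne l}(t-\rho_{l'})/(\rho_l-\rho_{l'})$. For $0\le j\le d$, the sum $\sum_la_{l,i}\rho_l^{\,j}$ is $1$ if $j=i$ and $0$ otherwise. Moreover,
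\[
|a_{l,i}|\le\frac{(3/2)^d(2d)^d}{l!\,(d-l)!}\le(6e)^d .
\]
Define
\[
\psi(l,\xi)=(d+1)\,a_{l,i}\,\chi_U(\xi)\prod_{j\in T}(1+\rho_l\xi_j)^{-1}.
\]
The last product reweights the coordinates in $T$ to be uniform. Hence $\E_{l,\xi}[\psi\,\chi_S(\xi)]$ equals $\sum_la_{l,i}\rho_l^{|S\setminus T|}$ if $S\cap T=U$, and equals $0$ otherwise. It follows that $q_{U,i}=\E_{l,\xi}[\psi\,q^\xi]$. The triangle inequality for the seminorm and Jensen's inequality now give
\[
\pE[q_{U,i}^2]^{1/2}\le\max|\psi|\cdot\pE'[q^2]^{1/2}\le(d+1)(6e)^d\,2^{|T|}\,\pE'[q^2]^{1/2}.
\]
Sum \eqref{eq:cs1} over the $(d+1)2^{|T|}$ pairs $(U,i)$. Using $(d+1)^2\le4^d$ and $d\le|T|$, we obtain $|\pE[\chi_Tq]|\le(96e)^{|T|}\,\pE'[q^2]^{1/2}$. Finally, $(96e)^2<10^5$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pseudo}]
Let $\Theta$ be the supremum of $\pE g$ over all level-$d$ pseudo-expectations. It is nonnegative, and it is finite by \eqref{eq:l1}. For every $T\subseteq[m]$, define
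\[
Y_{\sigma,T}(z)=\E_w\big[\chi_T(w)\,A_{\sigma,w}\,G_\sigma(wz)\big].
\]
This matrix-valued function has degree at most $d$ in $z$. Expanding $H_\sigma(wz)$ gives
\[
\varphi=\E_\sigma\sum_{|T|\ge k}\chi_T\,\langle Y_{\sigma,T},F_{\sigma,T}\rangle .
\]
Parseval's identity in $w$ gives $\sum_T\|Y_{\sigma,T}\|_F^2=\E_w\|AG\|_F^2$. Since $A^2\preceq A$,
\begin{equation}\label{eq:bessel}
g-\E_\sigma\sum_{T\subseteq[m]}\|Y_{\sigma,T}\|_F^2=\E_{\sigma,w}\big\|(A-A^2)^{1/2}G\big\|_F^2\ \in\ \Sigma_d .
\end{equation}

Take any level-$d$ pseudo-expectation $\pE$, and let $\pE'$ be given by Lemma~\ref{lem:cs}. The triangle inequality for the seminorm, followed by Cauchy--Schwarz over the entries, shows that
\[
\pE'\langle Y_{\sigma,T},F_{\sigma,T}\rangle^2\le\|F_{\sigma,T}\|_F^2\cdot\pE'\|Y_{\sigma,T}\|_F^2 .
\]
Consequently,
\begin{align*}
|\pE\varphi|
&\le\E_\sigma\sum_{|T|\ge k}10^{5|T|/2}\,\|F_{\sigma,T}\|_F\,\big(\pE'\|Y_{\sigma,T}\|_F^2\big)^{1/2}\\
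&\le\sqrt\eta\,\Big(\E_\sigma\sum_{T\subseteq[m]}\pE'\|Y_{\sigma,T}\|_F^2\Big)^{1/2}
\ \le\ \sqrt{\eta\,\pE'g}\ \le\ \sqrt{\eta\,\Theta},
\end{align*}
where the third inequality uses \eqref{eq:bessel}. Together with Lemma~\ref{lem:h} and \eqref{eq:l1}, this yields
\begin{equation}\label{eq:err}
|\pE f-\pE g|\le2\sqrt{\eta\,\Theta}+\eta\qquad\text{for every }\pE .
\end{equation}

We use \eqref{eq:err} twice. First, $\pE f\le1$ by \eqref{eq:l1}, so taking the supremum gives $\Theta\le1+2\sqrt{\eta\Theta}+\eta$. As $\eta\le1$, this forces $\sqrt\Theta\le\sqrt\eta+\sqrt{1+2\eta}<3$. Second, $\pE g\ge0$, so $\pE f\ge-6\sqrt\eta-\eta\ge-7\sqrt\eta$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
In case (b), $f$ is not constant, so $k\ge2$, and there is a level-$(k-1)$ pseudo-expectation with $\pE f<-\e$. In both cases $f\ne0$ and $\e\le1$: take $g=0$ in (a), and use \eqref{eq:l1} in (b).

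Let $r=\rk(N_b^f)\ge1$. The claim is trivial if $b<10^{10}L$ or if $r>e^{kL}\ge b^k$. In the remaining case, Proposition~\ref{prop:rep} applies. Put $\theta=10^5\cdot16e^3L/b$. Then $\theta\le\frac12$, and hence $\eta\le2r\theta^k$.

In case (a), Lemma~\ref{lem:L1} gives $\e\le3\sqrt\eta$. In case (b), either $\eta>1$, or Proposition~\ref{prop:pseudo} gives $\e\le7\sqrt\eta$. So in all cases $\e^2\le49\eta\le98\,r\theta^k\le r(98\,\theta)^k$. The theorem follows because $98\cdot10^5\cdot16e^3<10^{10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $b=\lfloor n/2m\rfloor\ge n/4m$. Map a column $x$ of $N_b^f$ to the string
\[
(x_1,-x_1,\ x_2,-x_2,\ \dots,\ x_m,-x_m,\ 1,\dots,1)\in\cube^n .
\]
Map a row $(\sigma,w)$ to the set that selects, from the $i$-th segment of length $2b$, the position holding $w_ix_{i,\sigma_i}$. This exhibits $N_b^f$ as a submatrix of $M_n^f$. Since $L\le\log(en/k)$, Theorem~\ref{thm:block} gives the result with $c_0=10^{-11}$.
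\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
Scale $f$ so that its maximum is $1$. The cone $\Sigma_{k-1}$ is closed and does not contain $f$, so hypothesis (a) holds for some $\e>0$. This proves the lower bound. For the upper bound, as in \cite{LRS15}, let $v(x)$ be the vector of all characters of degree at most $k$. Each row of $M_n^f$ is a sum of squares of linear forms in $v(x)$, so the matrices $v(x)v(x)^T$ serve as column factors.
\end{proof}

\section{Factoring averages of positive semidefinite matrices}\label{sec:smoothing}

We now prove Theorem~\ref{thm:smoothing}. Throughout this section, $0<\delta\le1$ and $p=1+\delta$. For $X\succ0$ with eigenvalues $\lambda_i$ and for symmetric $Y$, define
\[
\cQ(X,Y)=\sum_{i,j}(\lambda_i+\lambda_j)^{\delta-1}\,Y_{ij}^2,
\]
where $Y$ is written in an eigenbasis of $X$. We will show that $\cQ$ bounds the gain from averaging out a bit from below, and the cost of keeping a bit from above.

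\subsection{A single bit}

\begin{lemma}\label{lem:Q}
The function $\cQ$ is jointly convex. If $X'\succeq X\succ0$, then $\cQ(X',Y)\le\cQ(X,Y)$. For $t>0$, we have $\cQ(tX,Y)=t^{\delta-1}\cQ(X,Y)$.
\end{lemma}

\begin{proof}
The last claim is clear, as is the case $\delta=1$. For $\delta<1$, use the identity $\lambda^{\delta-1}=\frac{\sin\pi\delta}\pi\int_0^\infty(\lambda+a)^{-1}a^{\delta-1}\,da$. It shows that $\cQ$ is a positive mixture of the functions
\[
\sum_{i,j}\frac{Y_{ij}^2}{\lambda_i+\lambda_j+a}=\max_{Z=Z^T}\Big(2\langle Y,Z\rangle-2\Tr(ZXZ)-a\|Z\|_F^2\Big).
\]
Each of these is a maximum of functions that are affine in $(X,Y)$ and nonincreasing in $X$.
\end{proof}

\begin{lemma}[Gain from averaging]\label{lem:gain}
If $X\pm Y\succ0$, then
\[
\tfrac12\Tr(X+Y)^p+\tfrac12\Tr(X-Y)^p\ \ge\ \Tr X^p+\tfrac\delta4\,\cQ(X,Y).
\]
\end{lemma}

\begin{proof}
For $|t|\le1$, put $X_t=X+tY$ and $\phi(t)=\Tr X_t^p$. Note that $0\prec X_t\preceq2X$. Work in an eigenbasis of $X_t$, with eigenvalues $\lambda_i$. By \eqref{eq:DK}, the mean value theorem, and Lemma~\ref{lem:Q},
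\[
\phi''(t)=p\sum_{i,j}\frac{\lambda_i^\delta-\lambda_j^\delta}{\lambda_i-\lambda_j}\,Y_{ij}^2\ \ge\ \delta\,\cQ(X_t,Y)\ \ge\ \delta\,\cQ(2X,Y)\ \ge\ \tfrac\delta2\,\cQ(X,Y).
\]
Now use $\frac12\phi(1)+\frac12\phi(-1)-\phi(0)\ge\frac12\min\phi''$.
\end{proof}

When $X\pm Y\succeq0$, define symmetric matrices $U$ and $V$ by
\begin{equation}\label{eq:UV}
U+V=(X+Y)^{1/2},\qquad U-V=(X-Y)^{1/2}.
\end{equation}
Then $(U+uV)^2=X+uY$ for $u=\pm1$, and $U^2+V^2=X$.

\begin{lemma}[Cost of keeping a bit]\label{lem:cost}
If $X\pm Y\succ0$ and $K\ge1$, then
\[
\Tr(U^2+KV^2)^p\ \le\ \Tr X^p+4K^p\,\cQ(X,Y).
\]
\end{lemma}

\begin{proof}
For $t\ge1$, we have $0\prec U^2+tV^2\preceq tX$. Operator monotonicity gives
\[
\frac d{dt}\Tr(U^2+tV^2)^p=p\Tr\big(V^2(U^2+tV^2)^\delta\big)\le p\,t^\delta\,\Tr(V^2X^\delta).
\]
Integrating from $1$ to $K$, we get $\Tr(U^2+KV^2)^p\le\Tr X^p+K^p\Tr(V^2X^\delta)$. It remains to show that $\Tr(V^2X^\delta)\le4\cQ(X,Y)$.

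Let $X_t=X+tY$ and $R_t=\frac d{dt}X_t^{1/2}$, so that $V=\frac12\int_{-1}^1R_t\,dt$. By \eqref{eq:DK}, in an eigenbasis of $X_t$,
\[
\Tr(R_t^2X_t^\delta)=\sum_{i,j}\frac{\lambda_i^\delta\,Y_{ij}^2}{(\sqrt{\lambda_i}+\sqrt{\lambda_j})^2}\le\cQ(X_t,Y).
\]
For $|t|<1$, we have $X_t\succeq(1-|t|)X$. Hence $X^\delta\preceq(1-|t|)^{-\delta}X_t^\delta$, and Lemma~\ref{lem:Q} gives $\cQ(X_t,Y)\le(1-|t|)^{\delta-1}\cQ(X,Y)$. Combining these,
\[
\|R_tX^{\delta/2}\|_F^2=\Tr(R_t^2X^\delta)\le\frac{\cQ(X,Y)}{1-|t|}.
\]
By the triangle inequality,
\[
\|VX^{\delta/2}\|_F\le\frac12\int_{-1}^1\frac{\cQ(X,Y)^{1/2}}{\sqrt{1-|t|}}\,dt=2\,\cQ(X,Y)^{1/2}.\qedhere
\]
\end{proof}

\subsection{A single block}

From now on, $b\ge16/\delta$ and $K=(\delta b/16)^{1/p}\ge1$. To add up the gains from different bits, we use a martingale and joint convexity. This is the mechanism behind the subadditivity of matrix $\varphi$-entropies, due to Chen and Tropp \cite{CT14}.

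\begin{lemma}\label{lem:block}
For every $B:\cube^b\to\cS_+^N$, there are matrices $\Gamma_1,\dots,\Gamma_b\in\cS_+^{2N}$ such that
\[
\E_{j}\Tr\Gamma_j^p\le\E_x\Tr B(x)^p
\]
and, for all $j\in[b]$ and $u=\pm1$,
\[
\E_x[B(x)\mid x_j=u]=J(u)\,\Gamma_j\,J(u)^T,\qquad\text{where }J(u)=\begin{pmatrix}\Id&K^{-1/2}u\,\Id\end{pmatrix}.
\]
\end{lemma}

\begin{proof}
Let $X=\E B$ and $Y_j=\E[x_jB]$, so that $\E[B\mid x_j=u]=X+uY_j$. Define $U_j,V_j$ from $X,Y_j$ by \eqref{eq:UV}, and set
\[
\Gamma_j=\begin{pmatrix}U_j\\ \sqrt K\,V_j\end{pmatrix}\begin{pmatrix}U_j\\ \sqrt K\,V_j\end{pmatrix}^{T}.
\]
Then $J(u)\Gamma_jJ(u)^T=(U_j+uV_j)^2=X+uY_j$, as required. The nonzero eigenvalues of $\Gamma_j$ are those of $U_j^2+KV_j^2$.

Both sides of the desired inequality are continuous in $B$, so we may assume that $B(x)\succ0$ for all $x$. Let $B_j=\E[B\mid x_1,\dots,x_j]$. Then $B_j=B_{j-1}+x_j\Delta_j$, where $\Delta_j$ depends only on $x_1,\dots,x_{j-1}$. We have $\E B_{j-1}=X$ and $\E\Delta_j=Y_j$. Lemma~\ref{lem:gain} and Jensen's inequality give
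\[
\E\Tr B_j^p-\E\Tr B_{j-1}^p\ \ge\ \tfrac\delta4\,\E\,\cQ(B_{j-1},\Delta_j)\ \ge\ \tfrac\delta4\,\cQ(X,Y_j).
\]
Sum over $j$. Since $4K^p/b=\delta/4$, Lemma~\ref{lem:cost} now yields
\[
\E_j\Tr\Gamma_j^p\ \le\ \Tr X^p+\frac\delta4\sum_{j=1}^b\cQ(X,Y_j)\ \le\ \E\Tr B^p .\qedhere
\]
\end{proof}

\subsection{Many blocks}

Lemma~\ref{lem:block} holds in every dimension $N$ and loses nothing, so it can be applied to its own output.

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
For $u\in\cube^m$, let $J_m(u)$ be the $r\times2^mr$ matrix formed by the blocks $K^{-|T|/2}\chi_T(u)\,\Id_r$ for $T\subseteq[m]$. We claim that for every $B:(\cube^b)^m\to\cS_+^r$, there are matrices $\Gamma_\sigma\in\cS_+^{2^mr}$ with
\begin{equation}\label{eq:tensor}
\E_x[B(x)\mid x_\sigma=u]=J_m(u)\,\Gamma_\sigma\,J_m(u)^T,\qquad\E_\sigma\Tr\Gamma_\sigma^p\le\E_x\Tr B(x)^p .
\end{equation}

For $m=0$, take $\Gamma=B$. For $m\ge1$, write $\sigma=(\sigma',\sigma_m)$ and $u=(u',u_m)$. For each fixed value of the last block $x_m$, apply the claim to the first $m-1$ blocks, obtaining matrices $\Gamma_{\sigma'}(x_m)$. Then, for each $\sigma'$, apply Lemma~\ref{lem:block} to the function $x_m\mapsto\Gamma_{\sigma'}(x_m)$, obtaining matrices $\Gamma_{(\sigma',\sigma_m)}$. The identity in \eqref{eq:tensor} holds because $J_{m-1}(u')$ does not depend on $x_m$, and $J_m(u)=J_{m-1}(u')J(u_m)$. The inequality holds because
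\[
\E_{\sigma}\Tr\Gamma_\sigma^p\le\E_{\sigma'}\E_{x_m}\Tr\Gamma_{\sigma'}(x_m)^p\le\E_x\Tr B(x)^p .
\]
This proves the claim.

Put $F_\sigma(u)=J_m(u)\,\Gamma_\sigma^{1/2}$. Then $F_\sigma(u)F_\sigma(u)^T$ is the required conditional expectation. The coefficient $F_{\sigma,T}$ is $K^{-|T|/2}$ times the $T$-th block row of $\Gamma_\sigma^{1/2}$. Let $\Pi_j$ be the coordinate projection onto the blocks with $|T|=j$, which has rank $r\binom mj$. By H\"older's inequality for Schatten norms,
\[
K^j\sum_{|T|=j}\|F_{\sigma,T}\|_F^2=\Tr(\Pi_j\Gamma_\sigma)\le\left(r\binom mj\right)^{1-1/p}\|\Gamma_\sigma\|_p .
\]
Finally, $1-1/p\le\delta$, and $\E_\sigma\|\Gamma_\sigma\|_p\le(\E\Tr B^p)^{1/p}\le\beta$ by \eqref{eq:tensor}. This gives \eqref{eq:weights}.
\end{proof}

\section{The correlation, cut, and stable set polytopes}\label{sec:polytopes}

The upper bounds in Theorem~\ref{thm:polytopes} hold because each polytope has at most $2^n$ vertices. For the lower bounds, we first record a numerical consequence of Theorem~\ref{thm:main}. For $\lambda\ge1$, the function $y/(\lambda+\log y)$ is increasing on $[1,\infty)$, and at $y=C\lambda$ it is at least $C/(2+\log C)$. Taking $\lambda=\log(em/k)$ and $y=n/m$, we find a universal constant $C_0\ge2$ such that
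\begin{equation}\label{eq:base}
n\ge C_0\,m\log(em/k)\quad\Longrightarrow\quad\frac{c_0\,n}{m\log(en/k)}\ge2 .
\end{equation}

\subsection{The correlation and cut polytopes}

As in \cite{LRS15}, we use Grigoriev's lower bound for knapsack.

\begin{theorem}[\cite{Gri01a}; see also {\cite[\S5.1]{LRS15}}]\label{thm:knapsack}
For odd $m\ge3$, there is a pseudo-expectation of level $(m-1)/2$ on $\cube^m$ with $\pE[(z_1+\dots+z_m)^2]=0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:polytopes} for $\corr_n$ and $\cut_n$]
Let $m\ge3$ be odd, let $k=(m+1)/2$, and put
\[
f(z)=\frac{(z_1+\dots+z_m)^2-1}{m^2}.
\]
This function is quadratic and takes values in $[0,1]$, and $\sum_T|\hat f(T)|=1-m^{-2}$. Theorem~\ref{thm:knapsack} gives $\pE f=-m^{-2}$, so hypothesis (b) holds with $\e=1/(2m^2)$.

Let $m$ be the largest odd integer with $C_0\,m\log(2e)\le n$. By Theorem~\ref{thm:main} and \eqref{eq:base},
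\[
\rk(M_n^f)\ge2^k/(4m^4)=2^{\Omega(n)}.
\]
Substitute $x_i=2y_i-1$ with $y\in\{0,1\}^n$. Each row of $M_n^f$ becomes an affine function of $yy^T$ that is nonnegative on $\corr_n$. Hence Lemma~\ref{lem:lift} gives $\rk(\corr_n)\ge\rk(M_n^f)-1$. The bound for the cut polytope follows because $\cut_{n+1}$ is linearly isomorphic to $\corr_n$ \cite{DeS90}.
\end{proof}

\subsection{The stable set polytope}

The usual reduction from $\corr_n$ squares the number of vertices. We avoid this by applying Theorem~\ref{thm:block} to a sparse instance, with blocks of constant length. The instances come from the following theorem of Kothari, Mori, O'Donnell, and Witmer, which builds on \cite{Gri01b,Sch08,BCK15}.

\begin{theorem}[\cite{KMOW17}]\label{thm:kmow}
Suppose that the satisfying assignments of $P$ support a pairwise uniform distribution. There are $\gamma>0$ and $\Delta_0\ge2$ such that the following holds for large $m$ and $\Delta_0\le\Delta\le m^{0.45}$. With probability at least $\frac12$, a random instance of \textup{\textsc{max-$P$}} with $m$ variables and $\lceil\Delta m\rceil$ constraints has sum-of-squares value at least $1$ at level $\lfloor\gamma m/(\Delta^2\log\Delta)\rfloor$.
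\end{theorem}

By Hoeffding's inequality and a union bound, a random instance satisfies
\begin{equation}\label{eq:sound}
\opt(\inst)\le\rho_P+\Delta^{-1/2}
\end{equation}
with probability at least $1-2^me^{-2m}$. So for large $m$, some instance has both properties.

\begin{proof}[Proof of Theorem~\ref{thm:polytopes} for stable sets]
Take such an instance $\inst$ of \textsc{max 3-xor} with $\Delta=\max(\Delta_0,36)$, and put $f=\frac23-\inst$. Then $f$ satisfies hypothesis (b) with $\e=\frac14$ and some $k=\Omega(m)$. By Theorem~\ref{thm:block}, there is a constant $b$ for which $\rk(N_b^f)\ge2^{\Omega(m)}$.

We build a graph $G$ as follows. For each constraint of $\inst$, say on variables $i_1,i_2,i_3$, and each $(j_1,j_2,j_3)\in[b]^3$, create a group of eight vertices. These represent the assignments to $(x_{i_1,j_1},x_{i_2,j_2},x_{i_3,j_3})$. Join two vertices if they give different values to some variable. Then $G$ has $O(m)$ vertices, and each group is a clique.

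The independent sets that meet every group are exactly the sets $I_x$ of all vertices consistent with some $x\in(\cube^b)^m$. Their convex hull is a face of $\stab(G)$. The preimage of this face in a lift of $\stab(G)$ is a spectrahedron of the same size. Each row $x\mapsto f(wx_\sigma)$ of $N_b^f$ is an affine function of the indicator vector of $I_x$, and is nonnegative on the face. By Lemma~\ref{lem:lift}, $\rk(\stab(G))\ge2^{\Omega(m)}-1$. Adding isolated vertices gives the bound for every large $n$.
\end{proof}

\section{Optimality of sum-of-squares for max CSPs}\label{sec:csp}

Let $\inst$ be an instance on $m\le n$ variables with $\opt(\inst)\le s$. Each row of $M_n^{c-\inst}$ has the form $c-\inst'$, where $\inst'$ is a copy of $\inst$ on $m$ of the $n$ variables. If a relaxation of size $r$ achieves a $(c,s)$-approximation, then $c-\ell_{\inst'}$ is nonnegative on its spectrahedron for every such copy. So Lemma~\ref{lem:lift} gives
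\begin{equation}\label{eq:csp}
r+1\ge\rk(M_n^{c-\inst}).
\end{equation}

\subsection{Relaxations of polynomial size}

\begin{proof}[Proof of Theorem~\ref{thm:staircase}]
Level $d=\lfloor t\rfloor$ is a relaxation of size $O(n^t)$, which proves one direction. Conversely, suppose that level $d$ fails. Then some fixed instance $\inst$ has $\opt(\inst)\le s$ and $c-\inst\notin\Sigma_d$. The function $c-\inst$ is nonnegative, and its sum-of-squares degree is at least $2(d+1)$. By Corollary~\ref{cor:exponent} and \eqref{eq:csp}, every relaxation achieving a $(c,s)$-approximation has size $\Omega((n/\log n)^{d+1})$. This is not $O(n^t)$, because $t<d+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maxcut}]
We may assume that $\alpha\le1$. Level $1$ of the hierarchy is the Goemans--Williamson relaxation, and Feige and Schechtman \cite{FS02} proved that its integrality gap is $\alpha_{\mathrm{GW}}$. So there is a fixed instance $\inst$ whose level-$1$ value exceeds $c:=\opt(\inst)/\alpha$. Thus $c-\inst\notin\Sigma_1$. A relaxation as in the statement achieves a $(c,\opt(\inst))$-approximation. Now apply \eqref{eq:csp} and Corollary~\ref{cor:exponent}, with $k\ge2$.
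\end{proof}

\subsection{Relaxations of super-polynomial size}

\begin{proof}[Proof of Theorem~\ref{thm:allscales}]
By assumption, some instance $\inst$ on $m$ variables has $\opt(\inst)\le s$ and $c+\e-\inst\notin\Sigma_{k-1}$. Every nonnegative function lies in $\Sigma_m$, so $k\le m$.

By Cauchy--Schwarz, the absolute values of the Fourier coefficients of a single constraint sum to at most $2^{\kappa/2}$. The same is then true of $\inst$. Hence $f=2^{-\kappa/2-1}(c-\inst)$ satisfies hypothesis (b), with $2^{-\kappa/2-1}\e$ in place of $\e$. The first claim follows from Theorem~\ref{thm:main} and \eqref{eq:csp}, and the second from \eqref{eq:base}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairwise}]
Take $\tau_0=\min(\Delta_0^{-1/2},\,c-\rho_P)$. Put
\[
\Delta=\tau^{-2},\qquad m=\left\lfloor\frac n{C\log\Delta}\right\rfloor,\qquad k=\left\lfloor\frac{\gamma m}{\Delta^2\log\Delta}\right\rfloor+1,
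\]
where $C$ is a large constant depending on $P$. Since $\tau\ge n^{-1/5}$, we have $\Delta\le m^{0.45}$ and $2(k-1)\ge\kappa$ for large $n$. By Theorem~\ref{thm:kmow} and \eqref{eq:sound}, level $k-1$ does not achieve a $(c+\e,\rho_P+\tau)$-approximation on $m$ variables, where $\e=(1-c)/2$.

We have $\log(em/k)=O(\log\Delta)$, so $n\ge C_0\,m\log(em/k)$ when $C$ is large enough. Theorem~\ref{thm:allscales} now gives the lower bound $\Omega(2^k)$, and $k=\Omega(\tau^4n/\log^2(1/\tau))$.

For the last assertion, note that a $(c,s)$-approximation is also a $(c,\rho_P+\tau)$-approximation for the constant $\tau=\min(\tau_0,\,s-\rho_P)$.
\end{proof}

\begin{thebibliography}{FMPTW12}
\small

\bibitem[BCK15]{BCK15} B.~Barak, S.~O. Chan, and P.~K. Kothari. Sum of squares lower bounds from pairwise independence. In \emph{STOC}, 2015.

\bibitem[BDP15]{BDP15} J.~Bri\"et, D.~Dadush, and S.~Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. \emph{Math. Program.}, 153:179--199, 2015.

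\bibitem[Bha97]{Bha97} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem[CLRS13]{CLRS13} S.~O. Chan, J.~R. Lee, P.~Raghavendra, and D.~Steurer. Approximate constraint satisfaction requires large LP relaxations. In \emph{FOCS}, 2013.

\bibitem[CT14]{CT14} R.~Y. Chen and J.~A. Tropp. Subadditivity of matrix $\varphi$-entropy and concentration of random matrices. \emph{Electron. J. Probab.}, 19, 2014.

\bibitem[DeS90]{DeS90} C.~De~Simone. The cut polytope and the Boolean quadric polytope. \emph{Discrete Math.}, 79:71--75, 1990.

\bibitem[FMPTW12]{FMPTW12} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, and R.~de~Wolf. Linear vs.\ semidefinite extended formulations: exponential separation and strong lower bounds. In \emph{STOC}, 2012.

\bibitem[FS02]{FS02} U.~Feige and G.~Schechtman. On the optimality of the random hyperplane rounding technique for MAX CUT. \emph{Random Structures Algorithms}, 20:403--440, 2002.

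\bibitem[GHR26]{GHR26} S.~Gharibian, C.~Hecht, and D.~Rudolph. Semidefinite extension complexity of the separable set, with applications to approximate disentanglers. arXiv:2609.09033, 2026.

\bibitem[GPT13]{GPT13} J.~Gouveia, P.~A. Parrilo, and R.~R. Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.}, 38:248--264, 2013.

\bibitem[Gri01a]{Gri01a} D.~Grigoriev. Complexity of Positivstellensatz proofs for the knapsack. \emph{Comput. Complexity}, 10:139--154, 2001.

\bibitem[Gri01b]{Gri01b} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 259:613--622, 2001.

\bibitem[GW95]{GW95} M.~X. Goemans and D.~P. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J. ACM}, 42:1115--1145, 1995.

\bibitem[KL26]{KL26} P.~K. Kothari and A.~D. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.

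\bibitem[KMOW17]{KMOW17} P.~K. Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer. Sum of squares lower bounds for refuting any CSP. In \emph{STOC}, 2017.

\bibitem[KMR17]{KMR17} P.~K. Kothari, R.~Meka, and P.~Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. In \emph{STOC}, 2017.

\bibitem[KW60]{KW60} J.~Kiefer and J.~Wolfowitz. The equivalence of two extremum problems. \emph{Canad. J. Math.}, 12:363--366, 1960.

\bibitem[Las01]{Las01} J.~B. Lasserre. Global optimization with polynomials and the problem of moments. \emph{SIAM J. Optim.}, 11:796--817, 2001.

\bibitem[LRS15]{LRS15} J.~R. Lee, P.~Raghavendra, and D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. In \emph{STOC}, 2015. arXiv:1411.6317.

\bibitem[OD14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

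\bibitem[Ope26]{Ope26} OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, \texttt{github.com/openai/math}, October 2026.

\bibitem[Par00]{Par00} P.~A. Parrilo. \emph{Structured Semidefinite Programs and Semialgebraic Geometry Methods in Robustness and Optimization}. PhD thesis, Caltech, 2000.

\bibitem[Rot14]{Rot14} T.~Rothvo\ss. The matching polytope has exponential extension complexity. In \emph{STOC}, 2014.

\bibitem[Sch08]{Sch08} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

\bibitem[She11]{She11} A.~A. Sherstov. The pattern matrix method. \emph{SIAM J. Comput.}, 40:1969--2000, 2011.

\bibitem[Yan91]{Yan91} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.}, 43:441--466, 1991.

\end{thebibliography}

\end{document}
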